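# Sharp decay of large weak solutions of the compressible Navier–Stokes(–Fourier) equations in ℝ³, and stability of time-periodic flows under large perturbations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study weak solutions of the Navier–Stokes–Fourier system, and of the isentropic system with $\gamma>3/2$, in $\mathbb R^3$ with positive density at infinity. Vacuum and unbounded densities are allowed. Without external force, we show that the energy tends to zero for data of arbitrary size, at the optimal rate $t^{-3/2}$ for integrable data. For a time-periodic force of small size $\varepsilon$, the periodic flow is asymptotically stable, with the same rates, under perturbations whose energy is as large as a negative power of $\varepsilon$.

## 1. Introduction

### 1.1. Known results

Deguchi [D] proved that a small time-periodic force generates a time-periodic Navier–Stokes–Fourier flow in $\mathbb R^3$, and that its perturbations decay like solutions of the heat equation. Earlier work treats dimension $n\ge5$ [MUY] and the barotropic system [T]. The perturbations in [D] must be small in $\dot B^{1/2}_{2,\infty}\cap\dot H^5$.

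For incompressible fluids no such restriction is needed. Large weak solutions decay at the linear rate [S, W], and small time-dependent flows are stable under large $L^2$ perturbations [KPS, HS]. To my knowledge, no compressible analogue was known, even for zero force. The closest results are as follows.

* **Whole space, with rates.** Optimal decay is known for small smooth solutions [MN] and for discontinuous solutions of small energy [HW]. It is known for large strong solutions whose density is assumed uniformly bounded in a Hölder space [HHW]. Ni, Wang and Zhang [NWZ] allow a large $L^2$ norm, but require smallness in $\dot H^{1/2-\delta}\cap\dot H^3$.
* **Large weak solutions in bounded domains.** Convergence to equilibrium goes back to [FP]. Exponential rates are proved in [FZZ, PS, SX]. Feireisl, Lu and Sun [FLS] prove unconditional stability of small stationary heat-conducting flows.
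* **Large weak solutions in unbounded domains.** Chiodaroli and Feireisl [CF] prove convergence of ergodic averages when the density vanishes at infinity.

### 1.2. Setting

We normalize the state at infinity to $(\rho,u,\theta)=(1,0,1)$ and consider

$$
\begin{aligned}
&\partial_t\rho+\operatorname{div}(\rho u)=0,\\
&\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p=\operatorname{div}\mathbb S+\rho f,\\
&\partial_t(\rho s)+\operatorname{div}(\rho su)-\operatorname{div}(\kappa(\theta)\nabla\log\theta)=\varsigma+\mathfrak m .
\end{aligned}\tag{1.1}
$$

Here $\mathbb S=\mathbb S(\theta,\nabla u)$, with

$$
\mathbb S(\theta,Y)=\mu(\theta)\big(Y+Y^{T}-\tfrac23(\operatorname{tr}Y)I\big)+\eta(\theta)(\operatorname{tr}Y)I,\qquad
\varsigma=\frac{\mathbb S:\nabla u}{\theta}+\kappa|\nabla\log\theta|^2 .
$$

The defect $\mathfrak m$ is a nonnegative measure, which is zero for classical solutions. We treat the two standard classes in which large weak solutions exist.

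**(F) The full system** [FN1, FN2]. With $a>0$ and $X=\rho\theta^{-3/2}$,

$$
p=\theta^{5/2}P(X)+\tfrac a3\theta^4,\qquad \rho e=\tfrac32\theta^{5/2}P(X)+a\theta^4,\qquad \rho s=\rho S(X)+\tfrac{4a}3\theta^3 .
$$

We assume $P\in C^1[0,\infty)\cap C^\infty(0,\infty)$, $P(0)=0$, $P'>0$, and

$$
0<\tfrac53P-XP'\le CX,\qquad \lim_{X\to\infty}\frac{P}{X^{5/3}}>0,\qquad S'=-\frac32\,\frac{\frac53P-XP'}{X^2},\qquad S(\infty)=0 .
$$

The transport coefficients are smooth, with $\mu\sim1+\theta$, $\eta\ge0$, $|\mu'|+|\eta'|\le C$ and $\kappa\sim1+\theta^3$. We put $\gamma=5/3$.

**(B) The isentropic system** [L, FNP]. Here $p=a\rho^\gamma$ with $\gamma>3/2$, $\rho e=p/(\gamma-1)$, and $\mu>0$, $\eta\ge0$ are constant. We set $\theta\equiv1$, $s=0$, $\mathfrak m=0$. The third equation of (1.1), and the corresponding component of every vector below, is omitted.

In both cases Gibbs' relation holds and $p_\rho>0$. In case (F) also $e_\theta>0$. Moreover,

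$$
1+p\sim1+\rho e\sim 1+\rho^\gamma+\theta^4,\qquad |\rho s|+|p_\theta|\le C(1+\rho+\theta^3).\tag{1.2}
$$

A **reference flow of size $\delta$** is a classical solution $(r,U,\Theta)$ on $[0,\infty)\times\mathbb R^3$ such that $Z=(r-1,U,\Theta-1)$ satisfies

$$
\sup_{t\ge0}\big(\|Z\|_{L^{3,\infty}}+\|\nabla Z\|_{H^3}+\|f\|_{L^1\cap H^3}\big)\le\delta .
$$

It may decay only like $1/|x|$, and need not decay in time. We always take $\delta$ small. A tilde denotes evaluation on the reference flow.

Put $\sigma=\rho-r$, $w=u-U$ and $\tau=\theta-\Theta$. The relative energy is $E(t)=\int\mathfrak e\,dx$, where

$$
\mathfrak e=\tfrac12\rho|w|^2+\rho e-\Theta\rho s-\rho(\tilde e-\Theta\tilde s+\tilde p/r)+\tilde p .
$$

Define

$$
\Omega(t)=\{|\rho-1|>\tfrac12\}\cup\{|\theta-1|>\tfrac12\}\cup\{|w|>1\},
$$

$$
z=(\sigma,w,\tau)\mathbf 1_{\Omega^c},\qquad h=(1+\rho^\gamma+\theta^4+\rho|w|^2)\mathbf 1_\Omega,\qquad R=\int h .
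$$

By (1.2) and the standard coercivity estimate [FN2, §4.1],

$$
\mathfrak e\sim|z|^2+h,\qquad E\sim\|z\|_2^2+R.\tag{1.3}
$$

Thus $E^{1/2}$ plays the role of the $L^2$ distance to the reference flow.

We say that the **energy inequality holds from time $t_*$** if, for a.e. $t>t_*$,

$$
\begin{aligned}
E(t)+\int_{[t_*,t)\times\mathbb R^3}\!\Theta\,d(\varsigma+\mathfrak m)\le E(t_*)+\int_{t_*}^t\!\!\int\Big[&\mathbb S:\nabla U+\kappa\nabla\log\theta\cdot\nabla\Theta-(p-\tilde p)\operatorname{div}U\\
&-\rho w\cdot\big(\partial_tU+u\cdot\nabla U+r^{-1}\nabla\tilde p-f\big)\\
&-\rho(s-\tilde s)(\partial_t\Theta+u\cdot\nabla\Theta)-\frac\sigma r(\partial_t\tilde p+U\cdot\nabla\tilde p)\Big].
\end{aligned}\tag{1.4}
$$

This is the relative energy inequality of [FJN, FN2]. For $(r,U,\Theta)=(1,0,1)$ the bracket equals $\rho f\cdot u$, and (1.4) is the usual energy inequality.

A **weak solution relative to $(r,U,\Theta)$** consists of $\rho\ge0$, $u$, $\theta>0$ and $\mathfrak m\ge0$ with the following properties.

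* On bounded time intervals, $E\in L^\infty_t$, $\varsigma\in L^1_{t,x}$, and $u,\ \log\theta,\ \theta^{3/2}-1\in L^2_t\dot H^1$, where $\dot H^1\subset L^6$.
* The system (1.1) and the renormalized continuity equation hold in distributions, with initial data $(\rho_0,u_0,\theta_0)$, where $\rho_0\ge0$ and $\theta_0>0$.
* The energy inequality holds from time $0$.

The solution satisfies the **strong energy inequality** if (1.4) also holds from a.e. $t_*>0$. Weak solutions relative to $(1,0,1)$ are called **finite-energy** weak solutions. Statements about $E(t)$ are understood outside a null set of times.

Finally, let

$$
\mathcal U(\rho,u,\theta)=\big(\rho-1,\ \rho u,\ \rho s-\rho s(1,1)\big),\qquad V=\mathcal U(\rho,u,\theta)-\mathcal U(r,U,\Theta),
$$

and let $V_0$ be the initial value of $V$.

### 1.3. Results

All three theorems hold for both (F) and (B). Weak solutions in the statements are global in time.

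**Theorem 1 (no force, arbitrary data).** *Let $f=0$, and take any data of finite energy. Every finite-energy weak solution satisfies $\int_t^{t+1}E\to0$ as $t\to\infty$.*

*The following hold for every such solution with the strong energy inequality. Moreover, for every choice of data there is a weak solution for which they hold.*

1. *$E(t)\to0$.*
2. *If $V_0\in L^q$ with $1\le q<2$, then $E(t)\le C(1+t)^{-3(1/q-1/2)}$.*
3. *If $V_0\in L^1$ and $\int(\rho_0-1,\rho_0u_0)\,dx\ne0$, then $ct^{-3/2}\le E(t)\le Ct^{-3/2}$ for large $t$, with $c>0$.*

**Theorem 2 (large perturbations of a reference flow).** *There are $c_0,N_0>0$, depending only on the constitutive laws, with the following property. Let $M\ge1$, let the reference flow have size $\delta\le c_0M^{-N_0}$, and let the data satisfy $E(0)\le M$.*

*(a) Every weak solution satisfies $E(t)\le C(M)E(0)$ and $\int_t^{t+1}E\to0$.*

*(b) Every weak solution with the strong energy inequality satisfies $E(t)\to0$. If, for some $0<\alpha\le3/4$,*

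$$
\int_{|\xi|\le\ell}|\widehat V_0|^2\,d\xi\le K^2\ell^{4\alpha}\qquad(0<\ell\le1),\tag{1.5}
$$

*then*

$$
E(t)+\int_t^\infty\|\nabla(u-U,\theta-\Theta)\|_2^2\le C(M,K,\alpha)\,(E(0)+K^2)\,(1+t)^{-2\alpha}.\tag{1.6}
$$

*(c) There is a weak solution with these data for which the conclusions of (b) hold.*

Since $|V|\le C(|z|+h)$, condition (1.5) holds with $\alpha=\frac32(\frac1q-\frac12)$ whenever the initial perturbation is in $L^q$, $1\le q<2$. So (1.6) is the $L^2$ rate of [D], including the endpoint $q=1$.

**Theorem 3 (time-periodic flows).** *Let $f\in C(\mathbb R;L^1\cap H^3)$ be $T$-periodic, with norm at most $\varepsilon\le c/(1+T)$. There is a $T$-periodic solution $(\rho_T,u_T,\theta_T)$ which is a reference flow of size $C\varepsilon$. Put $M=c\,\varepsilon^{-1/N_0}$.*

1. *Theorem 2 applies to all perturbations of this flow with relative energy at most $M$.*
2. *For every finite-energy weak solution with initial energy at most $M$, the quantity*
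$$\|\mathcal U(\rho,u,\theta)-\mathcal U(\rho_T,u_T,\theta_T)\|_{L^1+L^6}$$
*tends to zero in the mean over $[t,t+1]$. Under the strong energy inequality it tends to zero without averaging.*

**Scope.** Theorem 1 has no smallness hypothesis. In Theorems 2 and 3 the admissible size of the force depends on the energy bound, and I do not know whether this dependence can be removed. The class (F) does not contain the constant-coefficient model of [D], which lies outside the Feireisl–Novotný existence theory. Also, [D] allows a slightly larger class of forces at low frequency.

**Method.** The energy inequality does not dissipate the density. We recover this dissipation by testing the momentum equation with $\nabla(\lambda^2-\Delta)^{-1}b$, where $b$ is a bounded truncation of the pressure perturbation. The length $\lambda^{-1}$ is chosen so large that the low-frequency part of $b$ is uniformly small. One estimate then controls vacuum, concentrations and density oscillations together. The low frequencies of $V$ solve the linearized system with sources controlled by this enlarged dissipation. The resulting recursion uses the energy inequality only from a dyadic sequence of times, and this can be arranged by restarting the solution.

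Pressure test functions go back to [L, FNP] and were used for decay in bounded domains in [FZZ, PS, FLS]. The treatment of low frequencies by Duhamel's formula follows [S, W]. Section 7 uses the critical spaces and divergence structure of [Y, D], and the period-map idea of [V].

## 2. The reduced energy inequality

From now on $c,C$ depend only on the constitutive laws, unless otherwise indicated. We write $A\lesssim B$ if $A\le CM^{C}B$. Each of the finitely many smallness conditions on $\delta$ below has the form $CM^C\delta\le1$. This determines $c_0$ and $N_0$. Sections 2–4 also apply to solutions on a finite time interval.

Put $\mathbf Z=(Z,\nabla Z)$ and $D_t=\partial_t+U\cdot\nabla$. Sobolev embedding and the equations give

$$
\|\mathbf Z\|_{L^{3,\infty}\cap L^\infty}+\|(\nabla\mathbf Z,\partial_tZ)\|_{L^2\cap L^\infty}\le C\delta .
$$

Since $\dot H^1\subset L^{6,2}$, we have the Hardy-type inequality and its dual:

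$$
\|gv\|_2\le C\|g\|_{L^{3,\infty}}\|\nabla v\|_2,\qquad \|gv\|_{\dot H^{-1}}\le C\|g\|_{L^{3,\infty}}\|v\|_2.\tag{2.1}
$$

Define

$$
Y=\nabla u-\frac\theta\Theta\nabla U=\nabla w-\frac\tau\Theta\nabla U,\qquad y=\nabla\log\frac\theta\Theta,\qquad \zeta=\theta^{3/2}-\Theta^{3/2},
$$

$$
d=\theta^{-1}\mathbb S(\theta,Y):Y+\kappa|y|^2,\qquad D=\int d\,dx .
$$

Introduce the Taylor remainders

$$
p^{(2)}=p-\tilde p-\tilde p_\rho\sigma-\tilde p_\theta\tau,\qquad s^{(2)}=\rho(s-\tilde s)-r(\tilde s_\rho\sigma+\tilde s_\theta\tau),
$$

and put

$$
Q=\int\Big[\frac\sigma r\,w\cdot\operatorname{div}\tilde{\mathbb S}+\rho w\otimes w:\nabla U+\rho(s-\tilde s)w\cdot\nabla\Theta+p^{(2)}\operatorname{div}U+s^{(2)}D_t\Theta\Big]dx .
$$

**Lemma 2.1.** *We have*

$$
\|Y\|_2^2+\|\nabla(w,\tau,\zeta,\log(\theta/\Theta))\|_2^2\le CD.\tag{2.2}
$$

*If the energy inequality holds from $t_*$, then*

$$
E(t)+c\int_{t_*}^tD+c\,\mathfrak m([t_*,t)\times\mathbb R^3)\le E(t_*)+\int_{t_*}^t|Q|.\tag{2.3}
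$$

*Proof.* We have

$$
\nabla\tau=\theta y+\tau\nabla\log\Theta,\qquad \nabla\zeta=\tfrac32(\theta^{3/2}y+\zeta\nabla\log\Theta).
$$

The last term in each identity is absorbed by (2.1). This bounds the thermal terms in (2.2). Since $\mu(\theta)/\theta\ge c$, Korn's inequality for the trace-free symmetric gradient gives $\|\nabla w\|_2\le CD^{1/2}+C\|\tau\nabla U\|_2$. This proves (2.2).

In (1.4) substitute $D_tU+r^{-1}\nabla\tilde p-f=r^{-1}\operatorname{div}\tilde{\mathbb S}$. The equation $D_tr=-r\operatorname{div}U$ and Maxwell's relation $\tilde s_\rho=-\tilde p_\theta/r^2$ give

$$
(p-\tilde p)\operatorname{div}U+\rho(s-\tilde s)D_t\Theta+\frac\sigma rD_t\tilde p=\tau\,rD_t\tilde s+p^{(2)}\operatorname{div}U+s^{(2)}D_t\Theta .
$$

In case (B), $\tau=0$. In case (F), $rD_t\tilde s=\operatorname{div}(\tilde\kappa\nabla\log\Theta)+\tilde\varsigma$. As $\Omega$ has finite measure, $w,\tau\in H^1$ for a.e. time, and we may integrate by parts. The spatial integral on the right of (1.4) becomes $-Q$, provided $\Theta\varsigma$ on the left is replaced by

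$$
\Theta\varsigma-\mathbb S:\nabla U-\kappa\nabla\log\theta\cdot\nabla\Theta-\tilde{\mathbb S}:\nabla w-\tilde\kappa\nabla\log\Theta\cdot\nabla\tau+\tau\tilde\varsigma .
$$

By the definitions of $Y$ and $y$, this expression equals

$$
\Theta d+\big(\mathbb S(\theta,Y)-\mathbb S(\Theta,Y)\big):\nabla U+(\Theta\kappa-\theta\tilde\kappa)\,y\cdot\nabla\log\Theta .
$$

Now $|\Theta\kappa-\theta\tilde\kappa|\le C|\tau|(1+\theta^2)\le C|\zeta|\sqrt\kappa$. So the last two terms are bounded by $C|\nabla Z|(|\tau||Y|+|\zeta|\sqrt\kappa|y|)$. By (2.1) and (2.2), their integral is at most $C\delta D$. ∎

To handle the set $\Omega$, put

$$
\varpi=(1+\rho+\theta^3)\mathbf 1_\Omega,\qquad h^*=h+\varpi\big(|w|+|\tau|+|\log(\theta/\Theta)|\big).
$$

Since $\|\varpi\|_{6/5}\le CR^{5/6}$,

$$
\int(h^*-h)\le CR^{5/6}D^{1/2}.\tag{2.4}
$$

The integrand of $Q$ is bounded by $C\delta(|z|^2+h^*)$. In particular $Q$ is locally integrable in time.

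## 3. Dissipation of the density

In Lemmas 3.1–3.3 we assume $E\le2M$ on the time interval considered. Then $R\lesssim1$ and $\|z\|_{L^2\cap L^\infty}\lesssim1$.

Fix a nondecreasing $\beta\in C^1[0,\infty)$ with $\beta\le p(\cdot,1)$, which equals $p(\cdot,1)$ on $[0,2]$ and is constant for large arguments. Put

$$
b=\beta(\rho)-\beta(r),\qquad b^l=\lambda^2(\lambda^2-\Delta)^{-1}b,\qquad b^h=b-b^l .
$$

Then $|b|\sim\min(1,|\sigma|)$, and $b$ has the sign of $\sigma$. In particular $\|b\|_2^2\le CE$.

The kernel of $\lambda^2(\lambda^2-\Delta)^{-1}$ has $L^1$ norm $1$ and $L^2$ norm $C\lambda^{3/2}$. Hence $\|b^l\|_\infty\le C\lambda^{3/2}M^{1/2}$. We fix $\lambda=cM^{-1/3}$ so small that, for some $c_1>0$,

$$
b^h\ge c_1\ \text{ on }\{\rho>\tfrac32\},\qquad b^h\le-c_1\ \text{ on }\{\rho<\tfrac12\}.\tag{3.1}
$$

Define

$$
N^2=\int b\,b^h=\|b^h\|_2^2+\lambda^{-2}\|\nabla b^l\|_2^2,\qquad \mathcal D=D+N^2+R .
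$$

The second expression for $N^2$ follows from Plancherel's theorem. By (2.4), $\int h^*\lesssim\mathcal D$.

**Lemma 3.1.** *We can write $z=z^l+z^h$ with $\|z^l\|_{\dot H^1}+\|z^h\|_2\lesssim\mathcal D^{1/2}$. For $v=z$ and $v=b$,*

$$
\begin{gathered}
\|gv\|_2\lesssim\|g\|_{L^{3,\infty}\cap L^\infty}\mathcal D^{1/2},\qquad
\|gv\|_{3/2}\lesssim\|g\|_{L^2\cap L^6}\mathcal D^{1/2},\\
\|gv\|_1\lesssim\|g\|_{L^{6/5}\cap L^2}\mathcal D^{1/2}.
\end{gathered}\tag{3.2}
$$

*Proof.* Such a splitting implies (3.2) by (2.1) and Hölder's inequality. Thus (3.2) holds for $b=b^l+b^h$.

Take $z^l=(b^l/p_\rho(1,1),w,\tau)$. By Taylor's formula,

$$
|z^h|\le C\big(|b^h|+(|Z|+|b|)|b|+(1+|w|+|\tau|)\mathbf 1_\Omega\big).
$$

Apply (3.2) for $b$ to the middle term. The last term has $L^2$ norm at most $C(R^{1/2}+R^{1/3}D^{1/2})$. ∎

**Lemma 3.2.** $|Q|\lesssim\delta\mathcal D$.

*Proof.* The set $\Omega$ contributes at most $C\delta\int h^*\lesssim\delta\mathcal D$.

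Each of $\operatorname{div}\tilde{\mathbb S}$, $\nabla U$, $\nabla\Theta$, $D_t\Theta$ is a constant-coefficient linear expression in $\nabla\mathbf Z$, up to $O(|\mathbf Z||\nabla\mathbf Z|)$. For $D_t\Theta$ this follows from the entropy equation. Off $\Omega$, their cofactors in $Q$ are smooth functions of $(Z,z)$ vanishing to second order at $z=0$. So the integrand there is

$$
\sum_iq_i(z)\Lambda_i(\nabla\mathbf Z)+O\big((|z|+|\mathbf Z|)\,|z|^2|\nabla\mathbf Z|\big),
$$

with constant quadratic forms $q_i$ and linear forms $\Lambda_i$. By (3.2), the integral of the error is at most

$$
C\big\|(|z|+|\mathbf Z|)z\big\|_2\,\big\||\nabla\mathbf Z|z\big\|_2\lesssim\delta\mathcal D .
$$

The main term may be integrated over $\mathbb R^3$, since $z=0$ on $\Omega$. Replacing $q_i(z)$ by $q_i(z^l)$ costs at most $C\|z^h\|_2\|(|z|+|z^l|)\nabla\mathbf Z\|_2\lesssim\delta\mathcal D$. Finally, integration by parts and (2.1) give

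$$
\Big|\int q_i(z^l)\Lambda_i(\nabla\mathbf Z)\Big|\le C\big\||\mathbf Z|z^l\big\|_2\|\nabla z^l\|_2\lesssim\delta\mathcal D .\qquad∎
$$

The next lemma is the main estimate.

**Lemma 3.3.** *For $t'<t''$,*

$$
\int_{t'}^{t''}\mathcal D\lesssim\operatorname*{ess\,sup}_{(t',t'')}E+\int_{t'}^{t''}D .
$$

*Proof.* The field $j=\rho w$ satisfies

$$
\partial_tj+\operatorname{div}(j\otimes u)+\nabla(p-\tilde p)=\operatorname{div}(\mathbb S-\tilde{\mathbb S})+k,\qquad
k=\frac\sigma r(\nabla\tilde p-\operatorname{div}\tilde{\mathbb S})-j\cdot\nabla U .
$$

Let $\phi=\nabla(\lambda^2-\Delta)^{-1}b$, so that $\operatorname{div}\phi=-b^h$. Plancherel's theorem and the Calderón–Zygmund inequality give

$$
\|\phi\|_{H^1}\lesssim N\le CE^{1/2},\qquad \|\phi\|_\infty+\|\nabla\phi\|_q\lesssim1\quad\text{for each fixed }q\in[2,\infty).
$$

Since $|j|\le C(|z|+h)$, the quantity $I=\int j\cdot\phi$ satisfies $|I|\lesssim E$. Testing with $\phi$ gives, in distributions in time,

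$$
I'+\int(p-\tilde p)b^h=\int j\cdot\partial_t\phi+\int j\otimes u:\nabla\phi-\int(\mathbb S-\tilde{\mathbb S}):\nabla\phi+\int k\cdot\phi.\tag{3.3}
$$

To justify this, first mollify $\phi$ in space. The mollified function is admissible, because $j$, $k$ and all fluxes lie in $L^2_t(L^1+L^2)$, and $\partial_t\phi\in L^2_{t,x}$ by Step 3. The bounds below then allow the mollification to be removed by dominated convergence.

Call a term *negligible* if it is $\lesssim D^{1/2}\mathcal D^{1/2}+\delta\mathcal D$ in absolute value. We use repeatedly that $R^{a}\lesssim\min(1,\mathcal D^{1/2})$ for $\frac12\le a\le1$.

**Step 1: the pressure.** Write $p-\tilde p=b+\pi_0+\pi_1$, where

$$
\pi_0=p(\rho,1)-\beta(\rho)\ge0,\qquad \pi_1=p(\rho,\theta)-p(\rho,1)-p(r,\Theta)+p(r,1).
$$

The function $\pi_0$ vanishes where $\rho\le2$. By (3.1),

$$
\int(b+\pi_0)b^h\ge N^2+c_1\int\pi_0 .
$$

Taylor's formula off $\Omega$, and (1.2) on $\Omega$, give

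$$
|\pi_1-p_\theta(1,1)\tau|\le C\big(|z||\tau|+|Z||z|+\varpi|\tau|+\delta h\big).
$$

The first two terms have $L^2$ norm $\lesssim D^{1/2}+\delta\mathcal D^{1/2}$, and we pair them with $\|b^h\|_2\le N$. The last two have negligible $L^1$ norm by (2.4), and $\|b^h\|_\infty\le C$. Also $\int\tau b^h=\int\nabla\tau\cdot\phi$ is negligible. Hence $\int\pi_1b^h$ is negligible.

**Step 2: control of $R$.** On $\Omega$ we have $1\le C(|b^h|^2+|\tau|+|w|)$, by (3.1). Also $\rho^\gamma\le C(1+\pi_0)$ and $\theta^4\le C(1+\theta^3|\tau|)$. Therefore

$$
h\le C\big(|b^h|^2+\pi_0+\varpi(|\tau|+|w|)+\rho|w|^2\mathbf 1_\Omega\big).
$$

Moreover $\int_\Omega\rho|w|^2\le\|\rho\mathbf 1_\Omega\|_{3/2}\|w\|_6^2\lesssim D$. With (2.4) and Step 1, this gives

$$
\int(p-\tilde p)b^h\ge c(N^2+R)-\text{(negligible terms)}.\tag{3.4}
$$

**Step 3: the time derivative.** Let $\psi(\rho)=\rho\beta'(\rho)-\beta(\rho)$. This function is bounded, and smooth near $1$. The renormalized continuity equation gives $\partial_tb=-\operatorname{div}(bu)-g_0$, where

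$$
g_0=\operatorname{div}(\beta(r)w)+\psi(\rho)\operatorname{div}w+(\psi(\rho)-\psi(r))\operatorname{div}U .
$$

We have $|g_0|\le C(|\nabla w|+|\nabla Z|(|w|+|b|))$ and $\|bw\|_2\le\|b\|_3\|w\|_6$. Hence

$$
\|g_0\|_2+\|bu\|_2\lesssim\mathcal D^{1/2},\qquad\|bu\|_6\lesssim1+\mathcal D^{1/2}.
$$

It follows that $\partial_t\phi=\nabla\Xi$, where $\Xi=(\lambda^2-\Delta)^{-1}\partial_tb$ satisfies

$$
\|\Xi\|_{H^1}\lesssim\mathcal D^{1/2},\qquad\|\nabla\Xi\|_6\lesssim1+\mathcal D^{1/2}.
$$

Write $j=w+(\rho-1)w$. By (2.1) and Hölder's inequality,

$$
\|(|Z|+|z|)w\|_2\lesssim D^{1/2},\qquad \|(1+\rho)w\mathbf 1_\Omega\|_{6/5}\le CR^{2/3}D^{1/2}.\tag{3.5}
$$

Integrating by parts in $\int w\cdot\nabla\Xi$, we obtain

$$
\Big|\int j\cdot\partial_t\phi\Big|\lesssim D^{1/2}\|\Xi\|_{H^1}+R^{2/3}D^{1/2}\|\nabla\Xi\|_6 .
$$

This is negligible.

**Step 4: convection.** We have

$$
|j\otimes u|\le C(|Z|+|z|)|w|+C\rho|w|\mathbf 1_\Omega+\rho|w|^2\mathbf 1_\Omega .
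$$

The first two terms give negligible contributions by (3.5). For the third, let $\gamma_0=\min(\gamma,2)$ and $1/q=2/3-1/\gamma_0$. Since $\gamma>3/2$, we have $6\le q<\infty$, and

$$
\int_\Omega\rho|w|^2|\nabla\phi|\le\|\rho\mathbf 1_\Omega\|_{\gamma_0}\|w\|_6^2\|\nabla\phi\|_q\lesssim D .
$$

**Step 5: the remaining terms.** From $|\mathbb S-\tilde{\mathbb S}|\le C(|\nabla w|+|\tau||\nabla U|+|\tau||\nabla w|)$ we get

$$
\int|\mathbb S-\tilde{\mathbb S}||\nabla\phi|\lesssim D^{1/2}N+\|\tau\|_6\|\nabla w\|_2\|\nabla\phi\|_3\lesssim D^{1/2}\mathcal D^{1/2}.
$$

From $|k|\le C(|\nabla\mathbf Z||z|+\delta h)$ we get $\int|k||\phi|\lesssim\delta\mathcal D$.

Insert these estimates and (3.4) in (3.3). Young's inequality and the smallness of $\delta$ yield $I'+c\mathcal D\le CM^CD$. Integrating in time proves the lemma. ∎

We now remove the assumption $E\le2M$.

**Proposition 3.4.** *Under the hypotheses of Theorem 2, every weak solution on $[0,T_1)$, $T_1\le\infty$, satisfies $E\le2M$. If the energy inequality holds from $t_*$, then*

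$$
\operatorname*{ess\,sup}_{(t_*,T_1)}E+\int_{t_*}^{T_1}\mathcal D+\mathfrak m([t_*,T_1)\times\mathbb R^3)\lesssim E(t_*).\tag{3.6}
$$

*Proof.* The function $\Phi(t)=E(0)+\int_0^t|Q|$ is continuous and nondecreasing. If $\Phi(t)\le2M$, then (2.3) gives $E\le2M$ on $(0,t)$ and $\int_0^tD\le CM$. Lemmas 3.2 and 3.3 then give $\Phi(t)\le M+CM^C\delta\le\frac32M$. By continuity, $\Phi\le2M$ on $[0,T_1)$.

Let $X$ be the left side of (3.6), with $T_1$ replaced by some $t<T_1$. It is finite. By (2.3) and the same two lemmas, $X\lesssim E(t_*)+\delta X$. Absorb the last term and let $t\to T_1$. ∎

## 4. Low frequencies

Let $\mathcal K'(\theta)=\kappa(\theta)/\theta$ and $\mathcal F=(\rho u,\ \rho u\otimes u+pI,\ (\rho s-\rho s(1,1))u)$. Then (1.1) reads

$$
\partial_t\mathcal U+\operatorname{div}\mathcal F=\big(0,\ \operatorname{div}\mathbb S+\rho f,\ \Delta\mathcal K(\theta)+\varsigma+\mathfrak m\big).
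$$

The matrix $L=\mathcal U'(1,0,1)$ is invertible. The linearization at $(1,0,1)$ is $\partial_t+\mathcal A$, where, with $v=(v_1,v_2,v_3)=L^{-1}V$,

$$
\mathcal AV=\operatorname{div}\big(\mathcal F'(1,0,1)v\big)-\big(0,\ \operatorname{div}\mathbb S(1,\nabla v_2),\ \kappa(1)\Delta v_3\big).
$$

Its symbol satisfies

$$
ce^{-C|\xi|^2t}|v|\le|e^{-t\widehat{\mathcal A}(\xi)}v|\le Ce^{-c|\xi|^2t}|v|\qquad(|\xi|\le1,\ t\ge0).\tag{4.1}
$$

The upper bound is classical [MN, UKS]. The lower bound follows from the linear energy identity, because the first-order part is symmetrizable.

Let $\Pi$ be the Fourier projection onto $\{|\xi|\le1\}$. By (4.1) and the Hausdorff–Young inequality,

$$
\|e^{-t\mathcal A}\Pi\partial^\nu g\|_2\le C(1+t)^{-\frac{|\nu|}2-\frac32(\frac1q-\frac12)}\|g\|_q\qquad(1\le q\le2,\ |\nu|\le2).\tag{4.2}
$$

For $q=1$ this also holds for finite measures.

**Lemma 4.1.** *We have*

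$$
\|\Pi V\|_2^2\lesssim E\lesssim\|\Pi V\|_2^2+\mathcal D.\tag{4.3}
$$

*Moreover,*

$$
\partial_tV+\mathcal AV=\sum_{1\le|\nu|\le2}\partial^\nu(F_\nu+G_\nu)+\sum_{|\nu|\le2}\partial^\nu H_\nu+(0,0,\mathfrak m),\tag{4.4}
$$

*where $H_0=(0,\sigma f,\varsigma-\tilde\varsigma)$ and*

$$
\|F\|_2\lesssim\delta\mathcal D^{1/2},\qquad\|F\|_{\dot H^{-1}}\lesssim\delta E^{1/2},\qquad
\|G\|_{3/2}+\|H\|_1\lesssim(\delta+E^{1/6})\mathcal D^{1/2}+\mathcal D.\tag{4.5}
$$

*Proof.* Taylor's formula and (1.2) give $|V-Lz|\le C((|Z|+|z|)|z|+h)$. Hence $\|\Pi V\|_2\le C(\|z\|_2+R)$ and, by (3.2), $\|\Pi(V-Lz)\|_2\lesssim\mathcal D^{1/2}$. Lemma 3.1 also gives $\|(1-\Pi)z\|_2\lesssim\mathcal D^{1/2}$. Now (4.3) follows from (1.3).

Similarly, for each $\Psi\in\{\mathcal F,u,\mathcal K(\theta)\}$,

$$
|\Psi-\tilde\Psi-\Psi'(1,0,1)L^{-1}V|\le C(|Z||z|+|z|^2+h^*).
$$

Also $|\mathbb S-\tilde{\mathbb S}-\mathbb S(1,\nabla w)|\le C((|Z|+|\tau|)|\nabla w|+|\tau||\nabla U|)$. Subtracting the two systems therefore gives (4.4), with

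$$
\begin{gathered}
|F|\le C|Z||z|,\qquad |G|\le C\big(|z|^2+(|Z|+|\tau|)|\nabla w|+|\tau||\nabla U|\big),\\
|H|\le C\big(h^*+|f||z|+|\varsigma-\tilde\varsigma|\big).
\end{gathered}\tag{4.6}
$$

The bounds on $F$ follow from (3.2) and (2.1). The bound on $G$ follows from (3.2), (2.2) and $\|z\|_{L^2\cap L^6}\lesssim E^{1/6}$.

For $H$ it remains to estimate $\varsigma-\tilde\varsigma$. Substitute $\nabla u=Y+\frac\theta\Theta\nabla U$ and $\nabla\log\theta=y+\nabla\log\Theta$ in $\varsigma$. Since $1+\theta^{3/2}\le C(1+|\zeta|)$,

$$
|\varsigma-\tilde\varsigma|\le d+C(1+|\zeta|)|\nabla Z|\,\big(|Y|+\sqrt\kappa|y|+|\zeta||\nabla Z|\big).
$$

By Cauchy–Schwarz, $\|\varsigma-\tilde\varsigma\|_1\le C(D+\delta D^{1/2})$. ∎

Call $(t_n)$ a *dyadic sequence* if $t_0=0$ and $2^n<t_n<2^{n+1}$ for $n\ge1$. Put $I_k=[t_k,t_{k+1})$ and

$$
d_k^2=\int_{I_k}\mathcal D+\mathfrak m(I_k\times\mathbb R^3),\qquad A_k=d_k+\operatorname*{ess\,sup}_{I_k}E^{1/2}.
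$$

By (3.6), $\sum_kd_k^2\lesssim1$ and $A_k\lesssim1$.

Duhamel's formula for $\Pi V(t)$ holds for a.e. $t$. For $t\in(t_{n-1},t_n]$ we write it as

$$
\Pi V(t)=e^{-t\mathcal A}\Pi V_0+\sum_{k<n}J_k(t),\tag{4.7}
$$

where $J_k(t)$ is the contribution of the right side of (4.4) on $I_k\cap[0,t)$.

**Lemma 4.2.** *For $t\in(t_{n-1},t_n]$ and $k<n$,*

$$
\|J_k(t)\|_2\lesssim2^{(k-n)/2}d_k,\tag{4.8}
$$

$$
\|J_k(t)\|_2\lesssim\big(2^{k-n}+2^{k/2-3n/4}\big)\big(\delta+A_k^{1/3}\big)A_k.\tag{4.9}
$$

*Proof.* Suppose first that $k\le n-4$. Then $t-t'\ge2^{n-2}$ for $t'\in I_k$, and $|I_k|\le2^{k+2}$. By (4.1) and (4.5), the contribution of $F$ is bounded by each of

$$
C2^{-n/2}\int_{I_k}\|F\|_2\lesssim\delta2^{(k-n)/2}d_k,\qquad C2^{-n}\int_{I_k}\|F\|_{\dot H^{-1}}\lesssim\delta2^{k-n}A_k .
$$

For $G$, $H$ and $\mathfrak m$, the time factor in (4.2) is at most $C(1+t-t')^{-3/4}$. Their contribution is therefore

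$$
\lesssim2^{-3n/4}\big((\delta+A_k^{1/3})2^{k/2}d_k+d_k^2\big).
$$

Now suppose that $k\ge n-3$. For each $\xi$, Cauchy–Schwarz in time gives

$$
\int_{I_k\cap[0,t)}|\xi|e^{-c|\xi|^2(t-t')}|\widehat F(t',\xi)|\,dt'\le C\Big(\int_{I_k}|\widehat F(t',\xi)|^2dt'\Big)^{1/2}.
$$

So $F$ contributes $\lesssim\delta d_k$. Since $(1+t)^{-3/4}\in L^2\cap L^\infty(0,\infty)$, the other terms contribute $\lesssim(\delta+A_k^{1/3})d_k+d_k^2$.

As $d_k\le A_k\lesssim1$, both assertions follow. ∎

## 5. Decay

**Proof of Theorem 2(a).** The uniform bound is (3.6). Fix any dyadic sequence. The first term of (4.7) tends to zero in $L^2$ by dominated convergence. The sum tends to zero by (4.8), because $(d_k)\in\ell^2$. Thus $\|\Pi V(t)\|_2\to0$. Since $\mathcal D\in L^1(0,\infty)$, (4.3) gives $\int_t^{t+1}E\to0$. ∎

For the rates, put $a_n=E(t_n)^{1/2}$. Call a dyadic sequence **good** if, for every $n\ge1$:

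* **(G1)** the energy inequality holds from $t_n$;
* **(G2)** formula (4.7) holds at $t=t_n$, and $a_n\lesssim a_k$ for all $k<n$;
* **(G3)** $a_n\lesssim\|\Pi V(t_n)\|_2+2^{-n/2}a_{n-1}$.

The constants are those supplied by the following selection rule.

**Selection rule.** Suppose a solution is defined up to time $2^{n+1}$, and the energy inequality holds from $t_0,\dots,t_{n-1}$. By (3.6), $\int_{2^n}^{2^{n+1}}\mathcal D\lesssim a_{n-1}^2$. Hence $\mathcal D(t)\lesssim2^{-n}a_{n-1}^2$ on a subset of $(2^n,2^{n+1})$ of positive measure. By (3.6) and (4.3), almost every $t_n$ in this subset satisfies (G2) and (G3).

In particular, every solution with the strong energy inequality has a good sequence. Theorem 2(b) therefore follows from the next proposition and (2.2).

**Proposition 5.1.** *If a weak solution has a good sequence, then $E(t)\to0$. Under (1.5),*

$$
E(t)+\int_t^\infty\mathcal D\le C(M,K,\alpha)(E(0)+K^2)(1+t)^{-2\alpha}.\tag{5.1}
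$$

*Proof.* By (G3), (4.7) and (4.8),

$$
a_n\lesssim\|e^{-t_n\mathcal A}\Pi V_0\|_2+2^{-n/2}+\sum_{k<n}2^{(k-n)/2}d_k.\tag{5.2}
$$

So $a_n\to0$. By (G1) and (3.6), $E(t)\to0$.

Assume (1.5). Then $\|e^{-t_n\mathcal A}\Pi V_0\|_2\le CK2^{-\alpha n}$. Young's convolution inequality in (5.2) gives $\sum_na_n^2\le C(M,K,\alpha)$. With (G2), this yields

$$
a_n^2\le C(M,K,\alpha)/(n+1).\tag{5.3}
$$

By (G1) and (3.6), $A_k\lesssim a_k$. Put $x_n=2^{\alpha n}a_n$, and use (4.9) in place of (4.8). Since $\alpha\le3/4$,

$$
2^{\alpha(n-k)}\big(2^{k-n}+2^{k/2-3n/4}\big)\le2^{(k-n)/4}+2^{-k/4}.
$$

Consequently

$$
x_n\lesssim K+2^{-n/2}x_{n-1}+\sum_{k<n}\big(2^{(k-n)/4}+2^{-k/4}\big)\big(\delta+a_k^{1/3}\big)x_k.\tag{5.4}
$$

The weights in the sum have total mass bounded independently of $n$, and the implicit constant is at most $CM^C$. By the smallness of $\delta$, the terms containing $\delta$ contribute at most $\frac14\max_{k<n}x_k$.

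By (5.3), there is $n_0=n_0(M,K,\alpha)$ such that, for $n>n_0$, the term $2^{-n/2}x_{n-1}$ and the remaining terms with $k\ge n_0$ together contribute at most $\frac14\max_{k<n}x_k$. For $k\le n_0$, (G2) gives $x_k\lesssim2^{n_0}a_0$. Hence

$$
x_n\le C(M,K,\alpha)(K+a_0)+\tfrac12\max_{k<n}x_k .
$$

By induction, $x_n\le2C(M,K,\alpha)(K+a_0)$. Applying (3.6) from each $t_n$ proves (5.1). ∎

**Proposition 5.2.** *Suppose that $f=0$, $Z=0$, $V_0\in L^1$ and $\mathbf m:=\int(\rho_0-1,\rho_0u_0)\ne0$. If the solution has a good sequence, then $\liminf_{t\to\infty}t^{3/2}E(t)>0$.*

*Proof.* Here $\delta=0$ and $F=0$. By (4.6), $G$ and $H$ belong to $L^1_{t,x}$ on bounded time intervals. The only undifferentiated source in (4.4) is in the entropy component. So, for each $m$, Duhamel's formula shows that $\widehat V(t_m,\xi)$ is continuous near $\xi=0$, and that its mass and momentum components at $\xi=0$ equal $\mathbf m$.

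Apply the lower bound in (4.1) on $|\xi|\le t^{-1/2}$. For all sufficiently large $t$,

$$
\|e^{-(t-t_m)\mathcal A}\Pi V(t_m)\|_2\ge c|\mathbf m|t^{-3/4},
$$

with $c$ independent of $m$. For $t\in(t_{n-1},t_n]$ and $n>m$,

$$
\Pi V(t)=e^{-(t-t_m)\mathcal A}\Pi V(t_m)+\sum_{m\le k<n}J_k(t).
$$

By (4.9) and (G2), the sum has norm $\lesssim a_m^{1/3}t^{-3/4}\sup_k2^{3k/4}a_k$. The supremum is finite by the proof of Proposition 5.1. Since $a_m\to0$, we can fix $m$ so that this norm is at most $\frac c2|\mathbf m|t^{-3/4}$. The first inequality in (4.3) finishes the proof. ∎

## 6. Existence of solutions with a good sequence

We use two standard results.

**(E1) Existence in a ball** ([FNP; NS, Ch. 7] for (B), [FN1, Thm. 3.1; FN2] for (F)). For bounded $f$ and finite-energy data, there is a global renormalized weak solution with no-slip and, in case (F), no-flux boundary conditions. It satisfies (1.4) on the ball, from the initial time, for every Lipschitz comparison triple with $r,\Theta>0$ and $U=0$ on the boundary [FJN; FN2, §3]. In [FN2] the force is zero and $\mathfrak m$ is discarded. The derivation adds the energy balance to the tested equations, including the entropy balance tested with $\Theta$, so both terms can be retained.

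**(E2) Local compactness** ([FNP; FN1, Ch. 3]; see [NS, Ch. 7; JJN] for expanding domains). Consider such solutions on expanding balls, with the same initial density. Suppose their energies, entropy productions, and $L^2_tH^1_x$ norms of $u_n$, $\log\theta_n$, $\theta_n^{3/2}$ are locally uniformly bounded. Along a subsequence, $\rho_n\rightharpoonup\rho$, $u_n\rightharpoonup u$, and $\theta_n\to\theta>0$ a.e. The limit satisfies the renormalized continuity equation, and the defect $\omega=\overline{\rho\log\rho}-\rho\log\rho\ge0$ satisfies

$$
\partial_t\omega+\operatorname{div}(\omega u)\le0,\qquad\omega|_{t=0}=0.\tag{6.1}
$$

If $\omega=0$, the densities converge strongly, and all conserved quantities and fluxes in (1.1) converge weakly in $L^1_{\rm loc}$ to the corresponding functions of the limit. Also $\varsigma_n+\mathfrak m_n$ converges to a measure which dominates $\varsigma$.

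**Lemma 6.1.** *There is $T_*=T_*(M)>0$ such that any data at any time $t_*$, with relative energy at most $2M$, generate a weak solution on $[t_*,t_*+T_*)$.*

*Proof.* Take $t_*=0$. Let $\chi$ be a smooth cutoff supported in the unit ball and equal to $1$ near $0$, and put $U_n=\chi(x/n)U$. Apply (E1) in $B_n$, with data $(\rho_0,\ u_0-U(0)+U_n(0),\ \theta_0)$ and comparison triple $(r,U_n,\Theta)$. The relative energies satisfy $E_n(0)\le2M$.

Each term on the right of (1.4) is a coefficient times one of the factors

$$
\mathbb S,\quad\kappa\nabla\log\theta,\quad p-\tilde p,\quad\sigma,\quad\rho w,\quad\rho w\otimes w,\quad\rho(s-\tilde s),\quad\rho(s-\tilde s)w .
$$

The coefficients are bounded in $L^\infty_t(L^2\cap L^\infty)$, and converge in $L^2\cap L^\infty$ for each $t$ as $n\to\infty$. Their limits vanish at spatial infinity. By (1.2), (1.3) and the Korn and Sobolev inequalities, each factor has $L^1+L^2$ norm at most $C(1+E_n)(1+\|\varsigma_n\|_1^{1/2})$. Therefore

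$$
E_n(t)+c\,(\varsigma_n+\mathfrak m_n)([0,t)\times B_n)\le2M+C\int_0^t(1+E_n)^2 .
$$

This gives uniform bounds up to a time $T_*(M)$. The local bounds required in (E2) follow from Poincaré's inequality, since the sets $\Omega_n(t)$ have bounded measure.

The function $g_n=\rho_n\log(\rho_n/r)-\rho_n+r\ge0$ satisfies $g_n^{6/5}\le C\mathfrak e_n$, and its weak limit dominates $\omega$. So $\omega\in L^\infty_tL^{6/5}$ and $\omega u\in L^1_{t,x}$. Testing (6.1) with $\chi(x/\ell)$ and letting $\ell\to\infty$ gives $\omega=0$. The limit therefore solves (1.1), where $\mathfrak m$ is the limiting entropy production minus $\varsigma$.

The left side of (1.4) is lower semicontinuous, after averaging in $t$. The right side converges locally by (E2). Its spatial tails are uniformly small, because the factors are bounded in $L^2_t(L^1+L^2)$ and the tails of the coefficients tend to zero in $L^2_t(L^2\cap L^\infty)$. Hence (1.4) holds for the limit. ∎

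**Proof of Theorem 2(c).** Suppose a weak solution on $[0,T_1)$ satisfies the energy inequality from each time in a finite set $\mathcal T\ni0$. For a.e. $t_*\in(\max\mathcal T,T_1)$, these inequalities and the time-integrated weak formulations hold with final time $t_*$. Also $E(t_*)\le2M$, by Proposition 3.4.

Discard the solution after $t_*$, and restart it from its state at $t_*$ using Lemma 6.1. The weak formulations and energy inequalities on the two intervals add. We obtain a weak solution on $[0,t_*+T_*)$ which satisfies the energy inequality from every time in $\mathcal T\cup\{t_*\}$. Since $T_*$ is fixed, finitely many restarts reach any prescribed time.

Now argue by induction. Given $t_0,\dots,t_{n-1}$, extend the solution to time $2^{n+1}$ without changing it on $[0,t_{n-1}]$. Choose $t_n$ by the selection rule, among the admissible restart times for $\mathcal T=\{t_0,\dots,t_{n-1}\}$, and restart at $t_n$. This gives (G1). Properties (G2) and (G3) involve only the solution up to $t_n$, so they are preserved.

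The resulting global weak solution has a good sequence, and Proposition 5.1 applies. ∎

**Proof of Theorem 1.** For $f=0$ the constant state is a reference flow of size $0$. Thus Theorem 2 applies with $M=\max(1,E(0))$, whatever the data. The lower bound is Proposition 5.2. ∎

## 7. Time-periodic flows

We first construct the flow that starts from rest.

**Lemma 7.1.** *Let $f\in C([0,\infty);L^1\cap H^3)$ have norm at most $\varepsilon$, with $\varepsilon$ small. The solution with $Z(0)=0$ is global, lies in $C([0,\infty);H^4)$, and is a reference flow of size $C\varepsilon$. Moreover $W=\mathcal U(r,U,\Theta)$ satisfies*

$$
\int_{|\xi|\le\ell}|\widehat W(t)|^2\le C\varepsilon^2t^2\ell^3\qquad(0<\ell\le1).\tag{7.1}
$$

*Proof.* A local $H^4$ solution exists. It continues as long as its $H^4$ norm stays bounded and $r,\Theta$ stay near $1$ [K, MN]. Put

$$
n(t)=\|\nabla Z\|_{H^3},\qquad X(t)=\sup_{[0,t]}\big(\|Z\|_{L^{3,\infty}}+n\big),
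$$

and work on an interval where $X$ is small.

*Low frequencies.* As in Section 4,

$$
\partial_tW+\mathcal AW=\sum_{1\le|\nu|\le2}\partial^\nu F_\nu+H,\qquad |F|\le C|Z||\mathbf Z|,\qquad H=(0,rf,\tilde\varsigma).
$$

Thus $\|\widehat F\|_{L^{3,\infty}}\le C\|F\|_{L^{3/2,\infty}}\le CX^2$ and $\|\widehat H\|_\infty\le C(\varepsilon+X^2)$. By (4.1), for $\ell\le1$,

$$
\|\widehat W(t)\|_{L^2(\ell/2\le|\xi|\le\ell)}\le C(\varepsilon+X^2)\,\ell^{3/2}\min(t,\ell^{-2}).\tag{7.2}
$$

In particular,

$$
\|\Pi W\|_{\dot B^{1/2}_{2,\infty}}+\|\nabla\Pi W\|_2\le C(\varepsilon+X^2).\tag{7.3}
$$

*Derivatives.* We use the energy method of [MN]. In the variables $Z$, the first-order part of the system is symmetrized by $\mathsf A=\operatorname{diag}(\tilde p_\rho/r,\ rI,\ r\tilde e_\theta/\Theta)$. Let $n_1=\|\nabla^2(U,\Theta)\|_{H^3}$.

Apply $\partial^\nu$, $1\le|\nu|\le4$, and multiply by $\mathsf A\partial^\nu Z$. By the usual product and commutator estimates, the nonlinear errors are at most $C(n^3+n^2n_1)$. After one integration by parts, the force contributes at most $C\varepsilon(n_1+n^2)$. Hence

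$$
\frac d{dt}\sum_{1\le|\nu|\le4}\int\mathsf A\partial^\nu Z\cdot\partial^\nu Z+cn_1^2\le C(n^3+\varepsilon^2).
$$

For $1\le|\nu|\le3$, the equations give

$$
\|\partial^\nu(\partial_tU+p_\rho(1,1)\nabla r)\|_2+\|\partial^\nu\partial_tr\|_2\le C(n_1+n^2+\varepsilon).
$$

Therefore

$$
\frac d{dt}\sum_{1\le|\nu|\le3}\int\partial^\nu U\cdot\nabla\partial^\nu r+c\|\nabla^2r\|_{H^2}^2\le C(n_1^2+n^3+\varepsilon^2).
$$

Adding a small multiple of this inequality to the preceding energy inequality gives a functional $\mathcal N\sim n^2$ with

$$
\mathcal N'+c\|\nabla^2Z\|_{H^2}^2\le C(X^3+\varepsilon^2).
$$

*Conclusion.* The map $Z\mapsto W$ is a local diffeomorphism fixing $0$. So (7.3) gives $\|\nabla Z\|_2\le C(\varepsilon+X^2+\|\nabla^2Z\|_2)$. It follows that $\mathcal N'+c\mathcal N\le C(X^3+\varepsilon^2)$, and hence $n\le C(\varepsilon+X^{3/2})$.

Since $\dot B^{1/2}_{2,\infty}\subset L^{3,\infty}$, (7.3) also gives $\|Z\|_{L^{3,\infty}}\le C(\varepsilon+X^2+n)$. Thus $X\le C(\varepsilon+X^{3/2})$, and $X\le C\varepsilon$ by continuity. Summing (7.2) over dyadic shells gives (7.1). In particular the $L^2$ norm stays finite on bounded time intervals, so the solution is global. ∎

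**Change of comparison state.** Let $Z$ be the flow of Lemma 7.1. Write $\mathfrak e_Z$ and $\mathfrak e_0$ for the energy densities relative to this flow and to $(1,0,1)$. Then

$$
\mathfrak e_Z=\mathfrak e_0+\varphi(Z)\cdot\mathcal U(\rho,u,\theta)+\varphi_0(Z),
$$

with smooth functions $\varphi(Z)=O(|Z|)$ and $\varphi_0(Z)=O(|Z|^2)$.

Since $Z\in C_tH^4\cap C^1_tH^2$, a density argument shows that $\varphi(Z)$ is an admissible test function for any finite-energy weak solution. Adding the resulting identity to the usual energy inequality gives (1.4), by the computation in [FJN; FN2, §3]. Thus every finite-energy weak solution is a weak solution relative to this flow, with the energy inequality valid from the same times, up to a null set. The two initial energies agree, because $Z(0)=0$.

**Proof of Theorem 3.** Since $f$ is periodic, $Z(\cdot+T)$ solves the same system. It is a classical finite-energy solution, so it satisfies the strong energy inequality relative to $Z$. By Lemma 7.1, its initial relative energy is at most $C\varepsilon^2(1+T)^2\le1$, and (1.5) holds with $\alpha=3/4$ and $K=1$.

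Proposition 5.1, with $M=1$, gives $\int_t^\infty\mathcal D\le C(1+t)^{-3/2}$. Here $\Omega$ is empty, so $z=Z(\cdot+T)-Z$. Lemma 3.1 and Cauchy–Schwarz on dyadic time intervals yield

$$
\int_t^\infty\|Z(t'+T)-Z(t')\|_{L^2+L^6}\,dt'\le C(1+t)^{-1/4}.
$$

Hence $Z(\cdot+nT)$ converges in $L^1_{\rm loc}([0,\infty);L^2+L^6)$ to a $T$-periodic limit $Z_T$, and

$$
\int_t^{t+T}\|Z-Z_T\|_{L^2+L^6}\le C(1+t)^{-1/4}.
$$

The translates are uniformly Lipschitz in $(t,x)$, so $\|(Z-Z_T)(t)\|_\infty\to0$. By interpolation with the bounds of Lemma 7.1, their first and second spatial derivatives also converge uniformly. Thus $Z_T$ is a classical solution. By lower semicontinuity it is a reference flow of size $C\varepsilon$. Assertion 1 now follows from Theorem 2.

Interpolation between $L^{3,\infty}$ and $L^\infty$ gives $\|(Z-Z_T)(t)\|_6\to0$. For a finite-energy weak solution with initial energy at most $M$, apply Theorem 2 relative to $Z$. Since

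$$
\|V\|_{L^1+L^6}\le C(R+\|z\|_6)\lesssim E^{1/6},
$$

assertion 2 follows from the triangle inequality. ∎
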